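\documentclass[letterpaper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\ex}{\mathrm{ex}}
\newcommand{\hgt}{\mathrm{ht}}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\title{Sharp bounds on the exchange of edges in $4$-cycle-free subgraphs of the hypercube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The odd layers of the $n$-dimensional hypercube form a $4$-cycle-free subgraph with half of the edges. We determine the best rate at which edges of this subgraph can be exchanged for new edges without creating a $4$-cycle. If a proportion $t$ of the odd layers is deleted, then, as $n\to\infty$, a proportion of at most $\sqrt{8\ln 2}\,t=2.3548\ldots t$ of the even layers can be added, and this bound is asymptotically attained as $t\to0$. Erd\H{o}s's conjecture that the Tur\'an density of the $4$-cycle is $1/2$ amounts to the rate being $1$. We also show that the best rate is $\sqrt{2\ln 2}$ if only three middle layers are changed. No computer is used.
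\end{abstract}

\section{Introduction}

Let $\Q_n$ denote the $n$-dimensional hypercube. Its vertices are the subsets of $[n]=\{1,\dots,n\}$, and its $e(\Q_n)=n2^{n-1}$ edges are the pairs $\{X,X\cup\{i\}\}$ with $i\notin X$. Such an edge belongs to \emph{layer} $|X|$. We write $\ex_{\Q}(n,C_4)$ for the largest size of a $C_4$-free subgraph of $\Q_n$, and put
$$\pi_{\Q}(C_4)=\lim_{n\to\infty}\frac{\ex_{\Q}(n,C_4)}{e(\Q_n)}.$$

Let $E_0$ and $E_1$ be the sets of edges in the even and in the odd layers. For $n\ge2$ each of them has $n2^{n-2}$ elements. A $4$-cycle, also called a \emph{square}, consists of two adjacent edges of $E_0$ and two adjacent edges of $E_1$. Hence $E_1$ is $C_4$-free and $\pi_{\Q}(C_4)\ge1/2$. Erd\H{o}s~\cite{Erdos} conjectured that equality holds.

Brass, Harborth and Nienborg~\cite{BHN} constructed $C_4$-free subgraphs of density $\frac12(1+n^{-1/2})$ when $n$ is a power of $4$. On the other side, Chung~\cite{Chung} proved $\pi_{\Q}(C_4)\le0.62284$, and Thomason and Wagner~\cite{TW} lowered this to $0.62256$. Flag algebras brought the bound to $0.6068$ in the work of Balogh, Hu, Lidick\'y and Liu~\cite{BHLL} and of Baber~\cite{Baber}, who went on to $0.60318$. The current record, $0.59088405$, is due to Zhou, Ma, Yang, Ren, Yang and Li~\cite{Zhou}.

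We study a finer question. For a subgraph $G$ of $\Q_n$, let
$$A(G)=E(G)\cap E_0\qquad\text{and}\qquad D(G)=E_1\setminus E(G)$$
be the edges that are \emph{added} to $E_1$ and \emph{deleted} from $E_1$ in order to obtain $G$. Since $e(G)=\frac12e(\Q_n)+|A(G)|-|D(G)|$, Erd\H{o}s's conjecture says that $|A(G)|\le|D(G)|+o(e(\Q_n))$ whenever $G$ is $C_4$-free. We find the correct coefficient of $|D(G)|$ in this inequality. Throughout the paper,
$$\gamma=\sqrt{2\ln2}=1.1774\ldots.$$

\begin{theorem}\label{thm:upper}
Every $C_4$-free subgraph $G$ of $\Q_n$ satisfies $|A(G)|\le2\gamma\left(|D(G)|+2^{n-2}\right)$.
\end{theorem}

\begin{theorem}\label{thm:lower}
For every $0<\kappa<2\gamma$ there is $t_0>0$ with the following property. If $0<t\le t_0$ and $n$ is sufficiently large, then $\Q_n$ has a $C_4$-free subgraph $G$ with
$$|D(G)|\le t|E_1|\qquad\text{and}\qquad|A(G)|\ge\kappa t|E_0|.$$
\end{theorem}

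Let $\Phi(t)$ be the upper limit, as $n\to\infty$, of the largest value of $|A(G)|/|E_0|$ over all $C_4$-free $G\subseteq\Q_n$ with $|D(G)|\le t|E_1|$. The two theorems give
$$\Phi(t)=\left(\sqrt{8\ln2}-o(1)\right)t\qquad\text{as }t\to0,$$
whereas the conjecture predicts $\Phi(t)=t$. In particular $\pi_{\Q}(C_4)>1/2$. The number $t_0$ that comes out of the proof is extremely small. We do not determine $\pi_{\Q}(C_4)$, and we do not lower the upper bound of~\cite{Zhou}.

The method also gives the sharp constant when only one layer receives new edges.

\begin{theorem}\label{thm:middle}
If $G\subseteq\Q_n$ is $C_4$-free and $A(G)$ lies in one layer, then $|A(G)|\le\gamma\left(|D(G)|+2^{n-1}\right)$. Conversely, for every $0<\kappa<\gamma$ there is $c>0$ such that for all large $n$ some $C_4$-free $G\subseteq\Q_n$ agrees with $E_1$ outside three consecutive middle layers, has $A(G)$ in one layer, and satisfies
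$$|A(G)|\ge\kappa|D(G)|+cn\binom{n}{\lfloor n/2\rfloor}.$$
\end{theorem}

The closest earlier constructions are those of Ellis, Ivan and Leader~\cite{EIL} for daisies, of Grebennikov and Marciano~\cite{GM} for $C_{10}$, and of Tompkins~\cite{Tompkins} for diamond-free families. They obtain positive density in the middle layers from vectors over a finite field. We use random families of sets for this purpose. The finite objects to which these families are applied come from a covering argument, which borrows walls, crossing graphs and the idea of canonical completion from the work of Haglund and Wise~\cite{HW} on special cube complexes. No result of~\cite{HW} is needed. We use Hrushovski's extension theorem~\cite{Hrushovski} and Hakimi's orientation theorem~\cite{Hakimi}, and we state each of them where it is applied.

Section~\ref{sec:method} develops the method, which reduces the construction to a problem about tournaments on the edges of a bipartite graph. Section~\ref{sec:example} illustrates it with a simple example that gives the rate $2$. Theorems~\ref{thm:upper} and~\ref{thm:lower} are proved in Sections~\ref{sec:upper} and~\ref{sec:lower}, and Theorem~\ref{thm:middle} in Section~\ref{sec:middle}.

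\section{The covering method for the hypercube}\label{sec:method}

Suppose that $xy$ and $xy'$ are added edges. Then the square through them must lose its other edge at $y$ or its other edge at $y'$. Recording which of the two is lost gives a tournament on the added edges at $x$, in which the outdegree of $xy$ is at most the number of deleted edges at $y$. We show that this counting condition is essentially the only constraint. We pass through three kinds of finite objects.

A \emph{layer graph} is a finite bipartite multigraph $J$ with the following data. Each vertex $x$ has a positive integer \emph{capacity} $r(x)$, and the capacities on the two sides have the same sum $R(J)$. Each vertex $x$ carries a tournament on the edges at $x$, in which every edge $xy$ beats fewer than $r(y)$ edges.

A \emph{scheme of length $L$} is a finite multigraph whose vertices have heights $\hgt(x)\in\{-1,0,\dots,2L\}$ and whose edges join consecutive heights. The height of an edge is that of its lower end. The edges of even height form the set $A$, and those of odd height form the set $D$. Each vertex $x$ carries a tournament on the $A$-edges at $x$, in which every $A$-edge $xy$ beats at most as many edges as there are $D$-edges at $y$.

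A \emph{pattern of length $L$} consists of two sets $A,D$ of edges of some $\Q_m$ and an integer $\ell$. A vertex $\Sigma\subseteq[m]$ has height $|\Sigma|-\ell$, and an edge again has the height of its lower end. We require that the edges of $A$ have heights in $\{0,2,\dots,2L-2\}$, that those of $D$ have heights in $\{-1,1,\dots,2L-1\}$, and that every square with two edges in $A$ has an edge in $D$.

Given $\theta>0$ and a scheme or a pattern, put
$$\alpha=\sum_{e\in A}\theta^{\hgt(e)},\qquad\beta=\sum_{e\in D}\theta^{\hgt(e)},\qquad\nu=\sum_x\theta^{\hgt(x)-1},$$
where the last sum is over the vertices that are lower ends of $A$-edges. We say that the scheme or pattern \emph{attains} $\kappa>0$ if there are $\theta,\delta>0$ such that
\begin{equation}\label{eq:attain}
\alpha>\kappa(1+\delta)^{4L^2}\left(\beta+\theta\alpha+\nu/\delta\right).
\end{equation}
The terms $\theta\alpha$ and $\nu/\delta$ pay for additional deletions in Lemma~\ref{lem:lift}. Finally, a sequence of layer graphs $J$ has \emph{rate} $\rho$ if $e(J)/R(J)\to\rho$ and $|V(J)|/R(J)\to0$.

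\begin{lemma}\label{lem:stack}
If there is a sequence of layer graphs of rate $\rho$ and $0<\kappa<\rho L/(L+1)$, then some scheme of length $L$ attains $\kappa$.
\end{lemma}

\begin{proof}
Take a member $J$ of the sequence, write $R=R(J)$, and call its two sides lower and upper. For a positive integer $q$, form $J_q$ by replacing each upper vertex $y$ with $q$ copies, each of capacity $qr(y)$. The copies inherit the tournament at $y$. At a lower vertex, the copies of two different edges are compared as the originals were, and the copies of a single edge are compared arbitrarily. An edge leading to a copy of $y$ then beats at most $q(r(y)-1)+q-1<qr(y)$ edges.

For $0\le k<L$, place $q^{2k}$ disjoint copies of $J_q$ with their sides at heights $2k$ and $2k+1$. The total capacity is $q^{2k}R$ at height $2k$ and $q^{2k+2}R$ at height $2k+1$. So for $0\le k\le L$ we can insert $q^{2k}R$ edges between heights $2k-1$ and $2k$ in such a way that each existing vertex receives as many as its capacity. At heights $-1$ and $2L$ we use new vertices of degree one. The result is a scheme, and with $\theta=1/q$ it has
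$$\alpha=Lq\,e(J),\qquad\beta=(L+1)qR,\qquad\nu\le Lq|V(J)|.$$
Choose $\delta$ so that $\kappa(1+\delta)^{4L^2}<\rho L/(L+1)$. Then \eqref{eq:attain} holds when $q$ is large and $J$ is far enough in the sequence.
\end{proof}

A scheme need not resemble a subgraph of a hypercube. The next lemma says that this can be repaired by passing to a covering graph.

\begin{lemma}\label{lem:cover}
If a scheme of length $L$ attains $\kappa$, then so does a pattern of length $L$.
\end{lemma}

\begin{proof}
Let $B$ be the scheme. Inequality \eqref{eq:attain} is linear in $\alpha,\beta,\nu$, so we may replace $B$ by one of its components. Let $\Delta$ be its maximum degree.

For each edge $e=xy$ we define a partial matching between the edges at $x$ and the edges at $y$. It specifies which edges are to become parallel. The edge $e$ is matched with itself. If $e\in D$, nothing else is matched. If $e\in A$, we match the edges that $e$ beats at $x$ with distinct $D$-edges at $y$, and the edges that $e$ beats at $y$ with distinct $D$-edges at $x$. Let $M_x(e)$ be the set of edges at $x$ that take part in this matching. We record two properties.
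\begin{itemize}
\item[(a)] Two matched edges other than $e$ both go up, or both go down, from $x$ and $y$.
\item[(b)] If $e\ne e'$ are edges at $x$ and $e\in M_x(e')$, then $e'\notin M_x(e)$.
\end{itemize}
Property (a) holds because the $A$-edges and the $D$-edges at a vertex point in opposite directions. Property (b) follows from the antisymmetry of the tournament if $e,e'\in A$, and is immediate otherwise.

Let $T$ be the universal covering tree of $B$, with the heights, tournaments and matchings lifted to it. Fix a root $o$ of $T$, and let $F$ be the group of deck transformations.

\medskip\noindent\emph{Step 1: walls.}
Consider the pairs $(x,e)$, where $e$ is an edge of $T$ at $x$. Link $(x,e')$ to $(y,e'')$ if $xy$ is an edge whose matching pairs $e'$ with $e''$. The components of the resulting graph are called \emph{walls}. A pair has at most one link over each edge of $T$, so a non-backtracking walk in a wall projects to a non-backtracking walk in $T$. Hence each wall projects isomorphically onto a subtree of $T$, its \emph{support}.

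The two pairs formed from one edge are linked, so every edge belongs to a wall. Let $W(x)$ be the set of walls of the edges at $x$. Distinct edges at $x$ have distinct walls, and the support of $w$ is $\{x:w\in W(x)\}$. For an edge $e=xy$, the set $W(x)\cap W(y)$ consists of the walls of the edges in $M_x(e)$. Two distinct walls \emph{cross} if they lie in a common set $W(x)$. The group $F$ permutes the walls and preserves crossing.

\medskip\noindent\emph{Step 2: a tree of cubes.}
Write $+$ for symmetric difference. Define finite sets of walls $p_x$ by $p_o=\emptyset$ and $p_x+p_y=\{w\}$ whenever $xy$ is an edge with wall $w$. Put
$$P_x=\{p:\ p+p_x\subseteq W(x)\},\qquad P=\bigcup_xP_x.$$
We claim the following.
\begin{itemize}
\item[(c)] For $p\in P$, the set $\{x:p\in P_x\}$ is a subtree of diameter at most $2\Delta$.
\item[(d)] The points $p_x$ are distinct.
\item[(e)] If $p$ and $p+\{w\}$ lie in $P$, then they lie in a common set $P_z$, and $w\in W(z)$.
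\end{itemize}

Let $p\in P_x$ and $p'\in P_y$, and let $z$ lie on the path from $x$ to $y$. If a wall $v$ is not in $W(z)$, then its support misses the path from $x$ to $z$ or the path from $z$ to $y$. Accordingly $v\notin p+p_z$ or $v\notin p'+p_z$. Therefore
\begin{equation}\label{eq:between}
p+p_z\subseteq W(z)\cup(p+p').
\end{equation}
Taking $p'=p$ shows that the set in (c) is a subtree. Now take $p'=p+\{w\}$. The support of $w$ meets the path from $x$ to $y$, since otherwise $w$ would lie in none of $p+p_x$, $p_x+p_y$ and $p_y+p'$. At a vertex $z$ of this intersection, \eqref{eq:between} gives (e).

Next let $x_0,\dots,x_l$ be a path with $p\in P_{x_i}$ for all $i$. Let $e_i=x_{i-1}x_i$ have wall $w_i$, and put $O_i=p+p_{x_i}$. Since $O_i=O_{i-1}+\{w_i\}$, both $O_{i-1}$ and $O_i$ are contained in $W(x_{i-1})\cap W(x_i)$. Suppose that $i<l$ and $|O_i|>|O_{i-1}|$. Then $w_i\in O_i\subseteq W(x_{i+1})$, so $e_i\in M_{x_i}(e_{i+1})$. By (b) we get $w_{i+1}\notin W(x_{i-1})$. Hence $w_{i+1}\notin O_i$ and $|O_{i+1}|>|O_i|$. So the numbers $|O_i|\in[0,\Delta]$ first decrease and then increase, which gives $l\le2\Delta$. If $p=p_{x_0}$, they increase from the start, so $p_{x_l}\ne p_{x_0}$ for $l>0$. This proves (c) and (d).

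\medskip\noindent\emph{Step 3: colouring the walls.}
Hrushovski's theorem~\cite{Hrushovski} states that every finite graph is an induced subgraph of a finite graph $\Gamma$ such that every isomorphism between two induced subgraphs of the given graph extends to an automorphism of $\Gamma$.

Let $T_0\subseteq T$ be a lift of a spanning tree of $B$. The translates $fT_0$, $f\in F$, partition $V(T)$. The group $F$ has a finite free basis for which two distinct translates $fT_0$ and $f'T_0$ are joined by an edge exactly when $f^{-1}f'$ has word length one. Let $W_1=\bigcup_{x\in T_0}W(x)$, and let $W_2$ be the union of the sets $fW_1$ over all $f$ of length at most $2\Delta$. Apply Hrushovski's theorem to the crossing graph on $W_2$. For each basis element $s$, extend the restriction of $s$ to $W_2\cap s^{-1}W_2$ to an automorphism $\tau(s)$ of $\Gamma$. This defines a homomorphism $\tau:F\to\mathrm{Aut}(\Gamma)$. By induction on the length of $f$,
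\begin{equation}\label{eq:tau}
\tau(f)w=fw\quad\text{if $w\in W_1$ and $f$ has length at most $2\Delta$.}
\end{equation}

For $x\in T_0$, $w\in W(x)$ and $f\in F$, give the wall $fw\in W(fx)$ the \emph{colour} $\tau(f)w\in V(\Gamma)$. If $fx$ and $f'x'$ are adjacent and $fw=f'w'$, then \eqref{eq:tau} gives $w=\tau(f^{-1}f')w'$, so the two colours agree. Supports are connected, so every wall $w$ has a well-defined colour $c(w)$. We have $c(fw)=\tau(f)c(w)$ for all $f$ and $w$, and $c$ is the identity on $W_2$. Translating $x$ into $T_0$ now shows the following.
\begin{itemize}
\item[(f)] Let $w\in W(x)$ and $w'\in W(y)$, where $x$ and $y$ are at distance at most $2\Delta$. Then $c(w)=c(w')$ if and only if $w=w'$. Moreover, $c(w)c(w')\in E(\Gamma)$ if and only if $w$ and $w'$ cross.
\end{itemize}
The subgroup $F_0=\ker\tau$ has finite index and preserves colours. From now on we identify $V(\Gamma)$ with $[N]$.

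\medskip\noindent\emph{Step 4: commuting involutions.}
For $k\in[N]$ and $p\in P$, there is at most one wall $w$ of colour $k$ with $p+\{w\}\in P$, by (c), (e) and (f). Let $\sigma_k$ send $p$ to $p+\{w\}$ if this wall exists, and let it fix $p$ otherwise. Then $\sigma_k$ is an involution of $P$.

We claim that $\sigma_j$ and $\sigma_k$ commute if $jk\in E(\Gamma)$. Suppose that both move $p$, through walls $w$ and $w'$. These walls cross, by (c), (e) and (f). So the supports of $w$ and $w'$ and the subtree in (c) intersect pairwise, and the Helly property of subtrees gives a common vertex $z$. The four points $p+O$ with $O\subseteq\{w,w'\}$ lie in $P_z$. Both involutions move each of these points, and they commute on them. Hence the set of points moved by both involutions is invariant under both, and so is its complement. On the complement the two involutions move disjoint sets of points, so they commute there too.

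The group $F$ acts on $P$ by $f\cdot p=p_{fo}+fp$, and $f\cdot p_x=p_{fx}$. Each $\sigma_k$ commutes with the action of $F_0$. We may therefore regard the $\sigma_k$ as elements of the group $\mathfrak S$ of permutations of the $F_0$-orbits on $P$, acting on the right. There are finitely many orbits, because $F_0$ has finitely many orbits on $V(T)$ and each $P_x$ is finite. So $\mathfrak S$ is finite.

\medskip\noindent\emph{Step 5: a finite cover in an abelian group.}
For $x\in V(T)$ and $0\le k\le N$, read the colours $j$ of the edges along the path from $o$ to $x$. Let $g_k(x)\in\mathfrak S$ be the product, in this order, of the corresponding $\sigma_j$ with $j\le k$. Put
$$u_k(x)=g_k(x)g_{k-1}(x)^{-1},\qquad u(x)=(u_1(x),\dots,u_N(x)).$$
If the edge $xy$ has colour $j$, then $g_k(y)=g_k(x)\sigma_j$ for $k\ge j$ and $g_k(y)=g_k(x)$ for $k<j$. Hence $u_k(y)=u_k(x)$ for all $k\ne j$.

The tuple $u(x)$ determines every $g_k(x)=u_k(x)\cdots u_1(x)$. The permutation $g_N(x)$ sends the orbit of $p_o$ to that of $p_x$, so by (d) the tuple determines the $F_0$-orbit of $x$. It thus determines the image of $x$ in $B$, the colour of each edge at $x$, and the value of $u$ at the other end of that edge. Identifying the vertices of $T$ with equal tuples therefore yields a finite connected covering graph $B'$ of $B$. It is a scheme, and it satisfies \eqref{eq:attain} because $\alpha,\beta,\nu$ are all multiplied by the degree of the cover.

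Define an injection $\varphi:V(B')\to\Z\oplus\Z^{[N]\times\mathfrak S}$ by
$$\varphi(x)=\Big(\hgt(x),\ \sum_{k=1}^N\mathbf e_{(k,u_k(x))}\Big),$$
where $\mathbf e$ denotes standard basis vectors. The \emph{vector} of an edge is the value of $\varphi$ at its upper end minus the value at its lower end. An edge of colour $k$ changes only $u_k$, and it does change $u_k$ because its ends have different heights. The edges at a vertex have distinct colours by (f), so they have distinct vectors.

Suppose that the matching of an edge $xy$ of colour $j$ pairs another edge $xx'$ with $yy'$. These two edges have a common colour $k$, and $jk\in E(\Gamma)$ by (f). We know that $u_k(y)=u_k(x)$. Also
$$u_k(y')=g_k(y)\sigma_kg_{k-1}(y)^{-1}=g_k(x)\sigma_kg_{k-1}(x)^{-1}=u_k(x').$$
The middle equality is clear if $j>k$, and follows from $\sigma_j\sigma_k\sigma_j=\sigma_k$ if $j<k$. Together with (a), this shows that matched edges have equal vectors.

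\medskip\noindent\emph{Step 6: passing to a hypercube.}
Let $\Xi$ be the set of edge vectors of $B'$. For $z\in\Z^\Xi$ put $\Psi(z)=\sum_\xi z_\xi\xi$, and let $\Lambda=\ker\Psi$. Since $B'$ is connected, for each of its vertices $x$ we can choose $z_x$ with $\Psi(z_x)=\varphi(x)-\varphi(o)$. The cosets $z_x+\Lambda$ are disjoint because $\varphi$ is injective. For every edge with lower end $x$, upper end $y$ and vector $\xi$, join each $z\in z_x+\Lambda$ to $z+\mathbf e_\xi\in z_y+\Lambda$. We obtain a subgraph of the grid $\Z^\Xi$ that covers $B'$, and in which matched edges are parallel. In particular, if an $A$-edge $zz'$ beats an $A$-edge $zz''$, then the other edge at $z'$ of the unit square through them is a $D$-edge.

Let $U$ be a large box with respect to a basis of $\Lambda$, and let $V=\bigcup_x(z_x+U)$. Keep the $A$-edges with both ends in $V$ and the $D$-edges with at least one end in $V$. Then every unit square with two kept $A$-edges has a kept $D$-edge. Each vertex of $B'$ has $|U|$ lifts in $V$. As the box grows, each edge of $B'$ has $(1+o(1))|U|$ kept lifts. So \eqref{eq:attain} still holds if the box is large enough.

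Finally, translate this finite graph so that all coordinates are non-negative, and send $z$ to the set $\{(\xi,i):1\le i\le z_\xi\}$. This embeds it in a hypercube and sends unit squares to squares. The size of the image of $z$ differs from the height of $z$ by a constant, since every $\xi$ has first coordinate $1$. We have obtained the required pattern.
\end{proof}

We now turn a pattern in a hypercube of fixed dimension into a configuration of positive density. Call $K$ \emph{central} if it is even and $|K-n/2|\le n^{2/3}$.

\begin{lemma}\label{lem:lift}
Suppose that a pattern of length $L$ attains $\kappa$. Then there is $c>0$ such that, for all large $n$ and all central $K$, there are sets $A_K\subseteq E_0$ and $D_K\subseteq E_1$ with the following properties. They lie in the layers $K-1,\dots,K+2L-1$. Every square with two edges in $A_K$ has an edge in $D_K$. Moreover,
$$|A_K|\ge\kappa|D_K|+cn\binom nK.$$
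\end{lemma}

\begin{proof}
Let $(A,D,\ell)$ be the pattern, lying in $\Q_m$, and let $\theta,\delta$ satisfy \eqref{eq:attain}. Put $\lambda=1+\delta$ and $\eps=\theta\lambda^{-\ell}$. Adding the same new elements to every vertex of the pattern increases $m$ and $\ell$ by equal amounts and leaves $\alpha,\beta,\nu$ unchanged. We may therefore assume that $m^2\eps$ is as small as we wish.

Let $s=\lfloor\delta K/\lambda\rfloor$. For each $a\in[m]$ and each $s$-set $C\subseteq[n]$, place on $C$ a Poisson number, with mean $\eps/\binom Ks$, of \emph{tokens of type} $a$. All these numbers are independent. A vertex $X$ of $\Q_n$ \emph{contains} the tokens placed on its subsets. It has \emph{state} $\Sigma\subseteq[m]$ if it contains exactly one token of each type in $\Sigma$ and no other token. An edge $XY$ with $X\subset Y$ \emph{creates} the tokens contained in $Y$ but not in $X$.

An edge of layer $K+k$ is put in $A_K$ if the states of its ends form an $A$-edge of height $k$. An edge $XY$ of layer $K+k$, where $X\subset Y$, is put in $D_K$ in each of the following cases.
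\begin{itemize}
\item[(D1)] The states of $X$ and $Y$ form a $D$-edge of height $k$.
\item[(D2)] For some $A$-edge $\{\Sigma,\Sigma\cup\{a\}\}$ of height $k-1$, the state of $X$ is $\Sigma\cup\{a\}$, and $XY$ creates exactly one token, which has type $a$.
\item[(D3)] The state of $X$ is the upper end of an $A$-edge of height $k-1$, and $XY$ creates at least two tokens.
\item[(D4)] $X$ and $Y$ have the same state, and it is the lower end of an $A$-edge of height $k+1$.
\end{itemize}

Consider a square with vertices $X$, $Y=X\cup\{i\}$, $Y'=X\cup\{j\}$ and $Z=X\cup\{i,j\}$.

Suppose first that $XY,XY'\in A_K$. Each of them creates one token, say of types $a$ and $b$ respectively. The edge $YZ$ creates the token created by $XY'$, together with all tokens of $Z$ placed on sets that contain both $i$ and $j$. The analogous statement holds for $Y'Z$. If there is a token of the latter kind, then $YZ\in D_K$ by (D3). If there is none and $a=b$, then $YZ\in D_K$ by (D2). Otherwise the four states form a square of $\Q_m$ with two edges in $A$, and (D1) applies to $YZ$ or to $Y'Z$.

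Suppose next that $YZ,Y'Z\in A_K$. Then $X$ contains all tokens of $Z$ except the ones created by these two edges. If they create the same token, then $XY\in D_K$ by (D4). If they create different tokens, then the types differ, since $Z$ has a state. The four states again form a square, and (D1) applies to $XY$ or to $XY'$. So the condition on squares holds for every outcome.

It remains to compute expectations as $n\to\infty$. All limits below are uniform over central $K$. Fix $-1\le k\le2L-1$ and an edge $XY$ of layer $K+k$. We have $\binom{K+k}s/\binom Ks\to\lambda^k$. So for each type, the numbers of tokens contained in $X$ and created by $XY$ are Poisson variables whose means tend to $\eps\lambda^k$ and $\delta\eps\lambda^k$. These $2m$ variables are independent. The probability that $X$ has a given state of size $\ell+k$, and that $XY$ creates exactly one token, of a given type, therefore tends to
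$$\omega_k=(\eps\lambda^k)^{\ell+k}\,\delta\eps\lambda^k\,e^{-m\eps\lambda^{k+1}}
=\omega\,\theta^k\lambda^{k(k+1)}e^{-m\eps\lambda^{k+1}},\qquad\text{where }\omega=\delta\eps^{\ell+1}.$$
This accounts for $A_K$, (D1) and (D2). In (D4) the state has size $\ell+k+1$, and for a given state the probability tends to $\omega_k/\delta$. In (D3), for a given state, the limiting probability is at most
$$(\eps\lambda^k)^{\ell+k}(m\delta\eps\lambda^k)^2=\omega\,\theta^k\lambda^{k(k+2)}\delta\cdot m^2\eps.$$
Note that $0\le k(k+1)\le4L^2$, and that each of the layers in question has $(1+o(1))\frac n2\binom nK$ edges. Given $\eta>0$, we first make $m^2\eps$ small and then take $n$ large, and we obtain
\begin{align*}
\E|A_K|&\ge(\alpha-\eta)\,\omega\,\frac n2\binom nK,\\
\E|D_K|&\le\left(\lambda^{4L^2}(\beta+\theta\alpha+\nu/\delta)+\eta\right)\omega\,\frac n2\binom nK.
\end{align*}
If $\eta$ is small, then \eqref{eq:attain} gives $\E(|A_K|-\kappa|D_K|)\ge cn\binom nK$ with $c>0$ independent of $n$ and $K$. Some outcome is at least as large as the expectation.
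\end{proof}

The following lemma summarises the method.

\begin{lemma}\label{lem:summary}
If there is a sequence of layer graphs of rate $\rho$, then the conclusion of Theorem~\ref{thm:lower} holds for every $0<\kappa<\rho$.
\end{lemma}

\begin{proof}
Choose $\kappa'$ and $L$ with $\kappa<\kappa'<\rho L/(L+1)$. Apply Lemmas~\ref{lem:stack}--\ref{lem:lift} with $\kappa'$, and consider the central $K$ that are multiples of $2L$. The corresponding sets $A_K$ occupy disjoint sets of layers, and for large $n$
$$\sum_K|A_K|\ge cn\sum_K\binom nK=(1+o(1))\frac{cn2^n}{2L}\ge\frac cL|E_0|.$$
Put $t_0=c/(\kappa L)$. Given $0<t\le t_0$, take a minimal collection of these $K$ for which $\sum|A_K|\ge\kappa t|E_0|$. Each $|A_K|$ is $O(|E_0|/\sqrt n)$, so the sum equals $(\kappa t+o(1))|E_0|$. Over this collection we then have $\sum|D_K|\le\sum|A_K|/\kappa'\le t|E_1|$ for large $n$.

Obtain $G$ from $E_1$ by deleting these sets $D_K$ and adding these sets $A_K$. The two even edges of a square lie in one layer. If both are in $G$, then they are in the same $A_K$, and an edge of the square has been deleted. Hence $G$ is $C_4$-free.
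\end{proof}

\section{Example with transitive tournaments}\label{sec:example}

Before optimising, we apply the method to a simple layer graph. It gives the rate $2$ in place of $2\gamma$.

Let $J=K_{h,h}$, and give the vertices on each side the capacities $1,2,\dots,h$. At a vertex $x$, let $xy$ beat $xy'$ whenever $r(y)>r(y')$. Then $xy$ beats exactly $r(y)-1$ edges, so $J$ is a layer graph. We have
$$e(J)=h^2,\qquad R(J)=\frac{h(h+1)}2,\qquad|V(J)|=2h.$$
These graphs have rate $2$, so Lemma~\ref{lem:summary} proves Theorem~\ref{thm:lower} for all $\kappa<2$.

No sequence of regular layer graphs does better, because a tournament on $h$ edges has average outdegree $(h-1)/2$. The optimal layer graphs in Section~\ref{sec:lower} have degrees spread over many scales.

\section{Proof of Theorem~\ref{thm:upper}}\label{sec:upper}

We split each added edge between its two ends, according to the numbers of deleted edges there. Define
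$$\psi(u)=\begin{cases}
2+\gamma^{-2}-2u/\gamma&\text{if }0\le u\le\gamma,\\
2/(\gamma u)-\gamma^{-2}&\text{if }\gamma\le u\le2\gamma,\\
0&\text{if }u\ge2\gamma.
\end{cases}$$
This function is continuous and non-increasing, and it is convex because $\gamma>1$. Since $\gamma^2=2\ln2$,
\begin{equation}\label{eq:integral}
\int_0^\infty\psi(u)\,du=\left(\gamma+\frac1\gamma\right)+\frac{2\ln2-1}{\gamma}=2\gamma.
\end{equation}
We also have
\begin{equation}\label{eq:pair}
\psi(u)+\psi(1/u)\ge2\qquad\text{for all }u>0.
\end{equation}
Indeed, we may assume $u\ge1$. On $[1,\gamma]$ the left side equals $4+2\gamma^{-2}-\frac2\gamma(u+1/u)$, which decreases to $2$. On $[\gamma,2\gamma]$ it equals $2$. For $u\ge2\gamma$ it is at least $\psi(1/(2\gamma))=2$.

Let $G\subseteq\Q_n$ be $C_4$-free. For a vertex $x$, let $N(x)$ be the set of its neighbours along edges of $A(G)$. Let $b(x)$ be $\frac12$ plus the number of edges of $D(G)$ at $x$.

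Let $Y\subseteq N(x)$. For distinct $y,y'\in Y$, the square through $xy$ and $xy'$ has an edge of $D(G)$ at $y$ or at $y'$. Different pairs give different edges. Hence
$$\sum_{y\in Y}b(y)\ge\binom{|Y|}2+\frac{|Y|}2=\frac{|Y|^2}2.$$
Write $v_+=\max(v,0)$. For $s\ge0$, the choice $Y=\{y\in N(x):b(y)<s\}$ gives
\begin{equation}\label{eq:hinge}
\sum_{y\in N(x)}(s-b(y))_+\le s|Y|-\frac{|Y|^2}2\le\frac{s^2}2.
\end{equation}
Since $\psi$ is convex and eventually zero, $\psi(u)=\int(s-u)_+\,d\mu(s)$, where $\mu$ is the non-negative measure $\psi''$. By \eqref{eq:integral} we have $\int\frac{s^2}2\,d\mu(s)=2\gamma$. So \eqref{eq:hinge} yields
$$\sum_{y\in N(x)}\psi\left(\frac{b(y)}{b(x)}\right)=\frac1{b(x)}\int\sum_{y\in N(x)}\big(s\,b(x)-b(y)\big)_+\,d\mu(s)\le2\gamma\,b(x).$$
We sum this over all $x$ with $N(x)\ne\emptyset$. By \eqref{eq:pair}, each edge of $A(G)$ contributes at least $2$ to the left side. Thus
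\begin{equation}\label{eq:main}
|A(G)|\le\gamma\sum_{x:\,N(x)\ne\emptyset}b(x).
\end{equation}
The sum on the right is at most $2|D(G)|+2^{n-1}$, and the theorem follows.\qed

\section{Proof of Theorem~\ref{thm:lower}}\label{sec:lower}

By Lemma~\ref{lem:summary}, it suffices to find layer graphs of rate $2\gamma$. The equality case of \eqref{eq:pair} suggests that the ratio of the capacities at the ends of an edge should lie between $\gamma$ and $2\gamma$.

Let $h$ be a large integer and let $Z=((h^2)!)^2$. For each integer $i\in[h,h^2]$, put $Z/i^2$ vertices of \emph{class} $i$ on each side of $J$, and give them capacity $i+9$. Whenever two classes satisfy $\gamma i\le j\le2\gamma i$, every vertex of class $i$ sends one edge to a vertex of class $j$ on the opposite side. The receiving ends are chosen as follows. For a fixed class $j$ and a fixed side, list the incoming edges in non-decreasing order of $i$, and deal them out cyclically to the $Z/j^2$ vertices.

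A class $i$ sends edges to at most $\gamma i+1$ classes, and to at least $\gamma i-1$ classes if $i\le h^2/(2\gamma)$. Therefore, as $h\to\infty$,
$$e(J)=(2\gamma+o(1))Z\ln h,\qquad R(J)=(1+o(1))Z\ln h,\qquad|V(J)|\le\frac{2R(J)}h.$$
So the rate is $2\gamma$, and it only remains to construct the tournaments.

Fix a vertex $x$ of class $j$. By the class of an edge at $x$ we mean the class of its other end. Define
$$g(u)=\begin{cases}
0&\text{if }u\le1/(2\gamma),\\
2\gamma-1/u&\text{if }1/(2\gamma)\le u\le1/\gamma,\\
\gamma&\text{if }1/\gamma\le u\le\gamma,\\
u&\text{if }u\ge\gamma.
\end{cases}$$
We claim that, for every $s$,
\begin{equation}\label{eq:prefix}
\text{at most $j\,g(s/j)+8$ edges at $x$ have class at most $s$.}
\end{equation}
The edges received by $x$ have classes in $[j/(2\gamma),j/\gamma]$. For $s$ in this interval, the cyclic dealing gives $x$ at most
$$1+\sum_{j/(2\gamma)\le i\le s}\frac{j^2}{i^2}\le1+4\gamma^2+j\left(2\gamma-\frac js\right)$$
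edges of class at most $s$. The edges sent by $x$ have distinct classes, all at least $\gamma j$. So for $s\ge\gamma j$, at most $s-\gamma j+1$ of them have class at most $s$. Since $4\gamma^2+2<8$, this proves \eqref{eq:prefix}.

For $z>0$, let $g^*(z)$ be the least $u$ with $g(u)\ge z$. Thus $g^*(z)=1/(2\gamma-z)$ for $z\le\gamma$, and $g^*(z)=z$ for $z>\gamma$. This function is non-decreasing, and
\begin{equation}\label{eq:landau}
\int_0^zg^*(v)\,dv\ge\frac{z^2}2\qquad\text{for all }z\ge0.
\end{equation}
To see this, note that on $[0,\gamma]$ the difference of the two sides is $\ln\frac{2\gamma}{2\gamma-z}-\frac{z^2}2$. It vanishes at $0$, and it vanishes at $\gamma$ because $\gamma^2=2\ln2$. Its derivative has the sign of $1-z(2\gamma-z)$, which is first positive and then negative. So the difference is non-negative on $[0,\gamma]$. For $z\ge\gamma$ it is zero.

Set aside eight edges at $x$ of smallest class, or all edges if there are at most eight. Let $s_1\le s_2\le\cdots$ be the classes of the remaining edges. By \eqref{eq:prefix} we have $k\le j\,g(s_k/j)$, that is, $s_k\ge j\,g^*(k/j)$. Now \eqref{eq:landau} gives
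$$s_1+\dots+s_k\ge j^2\int_0^{k/j}g^*(v)\,dv\ge\frac{k^2}2.$$
Hence the classes of any $k$ of the remaining edges add up to at least $\binom k2$.

Hakimi's theorem~\cite{Hakimi} states that, given non-negative integers $d(v)$, a graph has an orientation in which every vertex $v$ has outdegree at most $d(v)$ if and only if every vertex set $Y$ spans at most $\sum_{v\in Y}d(v)$ edges. Applied to a complete graph, it gives a tournament on the remaining edges at $x$ in which an edge of class $i$ beats at most $i$ edges. Let each remaining edge beat all the edges that were set aside, and compare the latter arbitrarily. Then an edge of class $i$ beats at most $i+8$ edges, which is less than the capacity of its other end. So $J$ is a layer graph, and the proof is complete.\qed

\section{Middle layers}\label{sec:middle}

In this section we prove Theorem~\ref{thm:middle}.

Suppose that $G$ is $C_4$-free and that $A(G)$ lies in layer $K$. Every vertex $x$ with $N(x)\ne\emptyset$ has size $K$ or $K+1$. No edge of $E_1$ joins two such vertices, so each deleted edge is counted at most once in \eqref{eq:main}. This gives $|A(G)|\le\gamma(|D(G)|+2^{n-1})$.

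For the converse, let $0<\kappa<\gamma$. The layer graphs of Section~\ref{sec:lower} have rate $2\gamma$, so Lemmas~\ref{lem:stack}--\ref{lem:lift} apply with $L=1$. Let $K$ be an even integer closest to $n/2$, and let $G$ have the edge set $(E_1\setminus D_K)\cup A_K$. Then $G$ is $C_4$-free, $A(G)$ lies in layer $K$, and $D(G)$ lies in the layers $K-1$ and $K+1$. Since $\binom nK=(1+o(1))\binom n{\lfloor n/2\rfloor}$, the required inequality follows from Lemma~\ref{lem:lift}.\qed

Taking $1<\kappa<\gamma$, we see that the edge densities of three consecutive middle layers in a $C_4$-free graph can add up to more than $2+c'$, where $c'>0$ does not depend on $n$.

\section{Conclusion}

We have determined the slope at $0$ of the function $\Phi$, which describes the trade-off between the even and the odd layers of a $C_4$-free subgraph of the hypercube. The Tur\'an density depends on the rest of this function, since
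$$\pi_{\Q}(C_4)=\frac12+\frac12\sup_{0\le t\le1}\big(\Phi(t)-t\big).$$
Our results do not give its value. Theorem~\ref{thm:upper} is far from sharp when $t$ is large. The construction, in turn, reaches only very small values of $t$: the covers in Lemma~\ref{lem:cover} are huge, and the density obtained in Lemma~\ref{lem:lift} decays rapidly with the dimension of the pattern. Much smaller patterns would be needed to get a lower bound on $\pi_{\Q}(C_4)$ of numerical interest.

The method relies on the fact that adding any single edge to $E_1$ creates no square. We have not found a way to apply it to $6$-cycles, the other problem treated in~\cite{BHLL} and~\cite{Baber}.

\end{document}
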